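# The sharp constant in Carleson's interpolation theorem

Claude

*Autonomous unpublished manuscript*

**Abstract.** Gorkin, Pott and Wick proved that a sequence in the disc is thin if and only if the $H^p$ interpolation constants of its tails, or their Carleson embedding constants, tend to 1. We replace this limit statement by the best possible upper bounds, for every separation constant $\delta$ and every $0<p\le\infty$. In particular, the best constant in Carleson's $H^\infty$ interpolation theorem is $\exp(t+\sinh t)$, where $\cosh t=1+\log(1/\delta)$. We also show that the best constant in the reproducing kernel test for Carleson measures is $e$, rather than the conjectured $2e$.

## 1. Introduction

Let $Z=(z_j)$ be a finite or infinite sequence of distinct points of the unit disc $\mathbb D$. Write $\rho(z,w)=|z-w|/|1-\bar wz|$, let $[z]$ be the unit mass at $z$, and put
$$\delta_j=\prod_{k\ne j}\rho(z_j,z_k),\qquad \delta(Z)=\inf_j\delta_j,\qquad \mu_Z=\sum_j(1-|z_j|^2)[z_j].$$
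The sequence is *thin* if $\delta_j\to1$. Its tails are $Z_N=(z_j)_{j\ge N}$.

For $0<p\le\infty$, let $M_p(Z)$ be the least $M\le\infty$ such that every $a\in\ell^p$ admits $f\in H^p$ with
$$(1-|z_j|^2)^{1/p}f(z_j)=a_j\ \text{ for all } j,\qquad \|f\|_p\le M\|a\|_{\ell^p}.$$
Let $h_z$ be the normalized reproducing kernel of $H^2$, and let $G_Z$ be the Gram matrix of $(h_{z_j})$. For a positive measure $\mu$ on $\mathbb D$, put
$$\mathcal C(\mu)=\sup_{\|f\|_2=1}\int|f|^2d\mu,\qquad \mathcal R(\mu)=\sup_{z\in\operatorname{supp}\mu}\int|h_z|^2d\mu .$$

### Previous results

Carleson [1] and Shapiro and Shields [11] proved that, for $p\ge1$, $M_p(Z)<\infty$ if and only if $\delta(Z)>0$.

The main theorem of Gorkin, Pott and Wick [6, Theorem 4.6] builds on Volberg [12]. It says that a Blaschke sequence is thin if and only if $M_p(Z_N)\to1$ for one, or all, $p\in[1,\infty]$, and if and only if $\mathcal C(\mu_{Z_N})\to1$. It includes some further equivalent formulations, but gives no rates.

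The best bounds for $M_\infty$ in terms of $\delta=\delta(Z)$ that I know of are
$$M_\infty(Z)\le\Big(\frac{1+\sqrt{1-\delta^2}}{\delta}\Big)^2,\qquad M_\infty(Z)\le\frac{2e+4e\log(1/\delta)}{\delta}.\tag{1}$$
The first is due to Earl [2]. The second comes from Jones's interpolation formula [7]; see [8, p. 268] and Nicolau, Ortega-Cerdà and Seip [9]. Using Earl's bound, Gorkin, McCarthy, Pott and Wick [5] obtained $\|G_Z-I\|\le4\varepsilon+O(\varepsilon^2)$ as $\varepsilon=\sqrt{1-\delta^2}\to0$.

Petermichl, Treil and Wick [10] proved $\mathcal C(\mu)\le2e\,\mathcal R(\mu)$ and conjectured that $2e$ is sharp. Similarly, [9] proves $c_H(Z)\le M_\infty(Z)\le2e\,c_H(Z)$ for Havin's characteristic
$$c_H(Z)=\sup_k\sum_j\frac{1-\rho(z_j,z_k)^2}{\delta_j}.$$

### New results

For $0<\delta\le1$ and $0<p\le\infty$, define $t\ge0$, $\Phi(\delta)$ and $\alpha=\alpha(p)$ by
$$\cosh t=1+\log\frac1\delta,\qquad \Phi(\delta)=\exp(1+t-e^{-t}),\qquad \alpha=\max\Big(0,1-\frac1p\Big).$$

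**Theorem 1.** *Let $0<\delta<1$ and $\delta(Z)\ge\delta$. Then*
$$\mathcal C(\mu_Z)\le\Phi(\delta),\qquad M_p(Z)\le\frac{\Phi(\delta)^{\alpha}}{\delta}\quad(0<p\le\infty).\tag{2}$$
*In particular,*
$$M_\infty(Z)\le e^{\,t+\sinh t},\qquad \exp(1-t-e^{t})\,I\le G_Z\le\exp(1+t-e^{-t})\,I.$$
*All these bounds are best possible. For each $\delta$ there is a sequence with $\delta(Z)=\delta$ such that it and all its tails give equality in (2), for all $p$ simultaneously.*

The case $p\le1$ is elementary and is included for completeness. For $p=\infty$, the comparison with (1) is as follows.

| $\delta$ | Earl's bound | Jones-type bound | exact value |
|---|---|---|---|
| 0.9 | 2.545 | 7.31 | 2.525 |
| 0.5 | 13.93 | 25.95 | 12.00 |
| 0.1 | 398.0 | 304.7 | 150.2 |
| $\to0$ | $\sim4\delta^{-2}$ | $\sim4e\,\delta^{-1}\log\frac1\delta$ | $\sim2e\,\delta^{-1}\log\frac1\delta$ |

The equivalences quoted from [6] are the endpoint $d=1$ of the next result.

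**Corollary 2.** *Let $Z$ be an infinite Blaschke sequence of distinct points, let $d=\liminf_j\delta_j$, and let $0<p\le\infty$.*

*(a) With the conventions $1/0=\Phi(0)=\infty$,*
$$\frac1d\le\lim_NM_p(Z_N)\le\frac{\Phi(d)^\alpha}{d},\qquad 2-d^2\le\lim_N\mathcal C(\mu_{Z_N})\le\Phi(d).$$
*The upper bounds are attained for every $d\in(0,1]$.*

*(b) If $Z$ is thin and $\varepsilon_N=\sqrt{1-\delta(Z_N)^2}$, then*
$$\limsup_N\frac{M_p(Z_N)-1}{\varepsilon_N}\le2\alpha,\qquad \limsup_N\frac{\mathcal C(\mu_{Z_N})-1}{\varepsilon_N}\le2,\qquad \limsup_N\frac{\|G_{Z_N}-I\|}{\varepsilon_N}\le2.$$
*One thin sequence gives equality in all three, for all $p$.*

The key is an embedding inequality that needs no separation hypothesis.

**Theorem 3.** *For every $Z$, every $\kappa>0$ and every $f\in H^2$,*
$$\sum_j\delta_j^{2\kappa}(1-|z_j|^2)|f(z_j)|^2\le\Big(1+\frac1\kappa\Big)\|f\|_2^2 .\tag{3}$$
*The constant is best possible for every $\kappa$.*

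Finally, we disprove the conjecture that $2e$ is sharp and find the correct constant.

**Theorem 4.** *Every positive measure $\mu$ on $\mathbb D$ satisfies $\mathcal C(\mu)\le e\,\mathcal R(\mu)$. The constant $e$ is best possible, even if the supremum defining $\mathcal R$ is taken over all of $\mathbb D$. Moreover $M_\infty(Z)\le e\,c_H(Z)$, and here too $e$ is best possible.*

## 2. Preliminaries

Throughout, $L=2\log(1/\delta)=2\cosh t-2$. For $\delta<1$, calculus gives
$$\Phi(\delta)=\min_{\kappa>0}\Big(1+\frac1\kappa\Big)\delta^{-2\kappa}.\tag{4}$$
The minimum occurs when $\kappa(1+\kappa)L=1$, that is, when $1+1/\kappa=e^t$. We also have
$$\Phi(\delta)\sim eL\quad(\delta\to0),\qquad \Phi(\delta)=1+2\varepsilon+O(\varepsilon^2)\quad(\varepsilon=\sqrt{1-\delta^2}\to0).\tag{5}$$

For each $0<q<\infty$, $\mathcal C(\mu)$ is also the best constant in $\int|f|^qd\mu\le C\|f\|_q^q$. To see this, replace $f$ by its outer factor and take a power. For real $s$, put
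$$C_s=C_s(Z)=\mathcal C\Big(\sum_j\delta_j^s(1-|z_j|^2)[z_j]\Big).$$
Thus $C_0=\mathcal C(\mu_Z)$. The next lemma is the classical duality argument of [1, 11].

**Lemma 5.** *Always $M_p(Z)\ge1/\delta(Z)$, with equality if $p\le1$. If $\delta(Z)>0$, $1<p\le\infty$ and $1/p+1/q=1$, then $M_p(Z)=C_{-q}^{1/q}$.*

*Proof.* By normal families, $M_p(Z)$ is the supremum of $M_p(F)$ over finite $F\subset Z$. As $F$ increases to $Z$, the numbers $\delta_j$ computed in $F$ decrease to those of $Z$. By monotone convergence we may therefore assume that $Z$ is finite.

Let $B$ be its Blaschke product, and let $B_j$ be $B$ with the $j$th factor removed. Then $\delta_j=|B_j(z_j)|=(1-|z_j|^2)|B'(z_j)|$.

If $f$ interpolates the $j$th unit vector, the standard pointwise bound for $f/B_j$ gives $1\le\delta_j\|f\|_p$. For $p\le1$, the interpolant $f=\sum_j a_jB_jh_{z_j}^{2/p}/B_j(z_j)$ satisfies $\|f\|_p^p\le\sum_j|a_j|^p\delta_j^{-p}$. This proves the first assertion.

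For $p>1$, let $f_0$ be a polynomial interpolant of $a$. By Hardy space duality [4, Ch. IV], the least norm of an interpolant is
$$\operatorname{dist}_{L^p}(f_0/B,H^p)=\sup_{\|g\|_{H^q}\le1}\Big|\frac1{2\pi i}\int_{\mathbb T}\frac{f_0g}{B}\,dz\Big|=\sup_{\|g\|_{H^q}\le1}\Big|\sum_j\frac{a_j\,g(z_j)}{(1-|z_j|^2)^{1/p}B'(z_j)}\Big|.$$
Taking the supremum over $\|a\|_{\ell^p}\le1$ gives
$$M_p(Z)^q=\sup_{\|g\|_{H^q}\le1}\sum_j\delta_j^{-q}(1-|z_j|^2)|g(z_j)|^q=C_{-q}.\qquad\square$$

We will often work in the upper half-plane $\mathbb H$, with boundary measure $d\sigma=dx/2\pi$. If $\phi:\mathbb H\to\mathbb D$ is conformal, then $f\mapsto(f\circ\phi)\sqrt{\phi'}$ is unitary between the two $H^2$ spaces. It transfers our statements to $\mathbb H$, with $1-|z|^2$ replaced by $2\operatorname{Im}z$ and with $\rho(z,w)=|z-w|/|z-\bar w|$. In the same way, $\mathcal C(\mu_Z)$ is Möbius invariant.

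For $z_j=x_j+iy_j\in\mathbb H$, write
$$K_j(z)=\frac{i}{z-\bar z_j},\qquad h_j=\sqrt{2y_j}\,K_j,\qquad b_j(z)=\frac{z-z_j}{z-\bar z_j},\qquad P_j(x)=\frac{2y_j}{|x-z_j|^2}.$$
Here $K_j$ is the reproducing kernel and $P_j\,d\sigma$ is harmonic measure at $z_j$. Since $P_j=2\operatorname{Re}K_j$ on $\mathbb R$,
$$s_{jk}:=\int P_jP_k\,d\sigma=\frac{2(y_j+y_k)}{|z_j-\bar z_k|^2}=|h_j(z_k)|^2+|h_k(z_j)|^2.\tag{6}$$
Every $f\in H^2(\mathbb H)$ has the form $f(z)=\int_0^\infty\hat f(\xi)e^{i\xi z}d\xi$, with $\|f\|_2^2=\int_0^\infty|\hat f|^2d\xi$. Put
$$D(f)=\int_0^\infty\xi\,|\hat f(\xi)|^2d\xi .$$

## 3. Proof of inequality (3)

Deleting points increases the remaining $\delta_j$, so it suffices to treat a finite set $Z=\{z_1,\dots,z_n\}\subset\mathbb H$.

The plan is to slide $Z$ down towards the real axis. If the best constant for $Z$ exceeds $1+1/\kappa$, we show that sliding increases it. When a point reaches the axis it decouples from the others, so induction on $n$ gives a contradiction.

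**Lemma 6.** *Let $f=\sum_{j=1}^n c_jK_j$ and $r_j=\delta_j|c_j|/(2y_j)$. Then*
$$\int|f|^2P_j\,d\sigma\ge|f(z_j)|^2+r_j^2\quad\text{for each } j,\qquad D(f)\ge\sum_jr_j^2.$$

*Proof.* Let $B=b_1\cdots b_n$ and $f^*(z)=\overline{f(\bar z)}$. The function $Bf^*$ is bounded and analytic in $\mathbb H$, and its modulus at $z_j$ is $|c_jB'(z_j)|=r_j$. Therefore
$$\Big|\int B\bar f\,P_j\,d\sigma\Big|=r_j.\tag{7}$$
The functions $1$ and $B$ are orthonormal in $L^2(P_j\,d\sigma)$, so Bessel's inequality gives the first claim.

For the second, let $\varphi_j=b_1\cdots b_{j-1}h_j$ and $\psi_j=b_{j+1}\cdots b_nh_j$. Each family is orthonormal in $H^2$; these are Takenaka–Malmquist systems. Hence the functions $\hat\varphi_j(\xi)\hat\psi_j(\zeta)$ are orthonormal in $L^2((0,\infty)^2)$.

In that space, the function $\hat f(\xi+\zeta)$ has squared norm $D(f)$. On $\mathbb R$ we have $\varphi_j\psi_j=-BP_j$, so
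$$\iint\hat\varphi_j(\xi)\hat\psi_j(\zeta)\overline{\hat f(\xi+\zeta)}\,d\xi\,d\zeta=\int\varphi_j\psi_j\bar f\,d\sigma=-\int B\bar f\,P_j\,d\sigma .$$
Now apply (7) and Bessel's inequality again. $\square$

Fix $\kappa>0$ and put $w_j=2y_j\delta_j^{2\kappa}$. Let $\Lambda(Z)=C_{2\kappa}(Z)$. This is the largest eigenvalue of the positive finite-rank operator $f\mapsto\sum_j w_jf(z_j)K_j$.

**Lemma 7.** *If $\Lambda(Z)>1+1/\kappa$, then $\Lambda(Z-i\tau)>\Lambda(Z)$ for all sufficiently small $\tau>0$.*

*Proof.* Write $\Lambda=\Lambda(Z)$, and let $f\ne0$ be a corresponding eigenfunction. Then $f=\sum c_jK_j$ with $c_j=w_jf(z_j)/\Lambda$. Put $a_j=\delta_j^{2\kappa}|f(z_j)|^2/\Lambda$. These numbers are not all zero, and
$$c_j\overline{f(z_j)}=2y_ja_j,\qquad |f(z_j)|^2=\Lambda\delta_j^{-2\kappa}a_j,\qquad r_j^2=\Lambda^{-1}\delta_j^{2+2\kappa}a_j.\tag{8}$$

The rational function $ff^*$ vanishes at infinity. Its principal parts are $2y_ja_jK_j$ at $\bar z_j$ and $2y_ja_jK_j^*$ at $z_j$. Hence
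$$|f|^2=\sum_j2y_ja_jP_j\quad\text{on }\mathbb R.\tag{9}$$

The weights of $Z-i\tau$ are
$$w_j(\tau)=2(y_j-\tau)\prod_{k\ne j}\frac{|z_j-z_k|^{2\kappa}}{|z_j-\bar z_k-2i\tau|^{2\kappa}}.$$
Since $s_{jj}=1/y_j$,
$$\frac{w_j'(0)}{w_j}=-\frac1{y_j}+2\kappa\sum_{k\ne j}s_{jk}=-\frac{1+2\kappa}{y_j}+2\kappa\sum_{k=1}^ns_{jk}.$$

We test $Z-i\tau$ with the function $f(\cdot+i\tau)$. Set
$$Q(\tau)=\sum_jw_j(\tau)|f(z_j)|^2-\Lambda\|f(\cdot+i\tau)\|_2^2 .$$
As $Q(0)=0$, it suffices to prove $Q'(0)>0$.

The derivative of $\|f(\cdot+i\tau)\|_2^2$ at $0$ is $-2D(f)$, and $w_j|f(z_j)|^2=2\Lambda y_ja_j$. Using (6) and (9), and then Lemma 6 and (8), we obtain
$$\begin{aligned}
\frac{Q'(0)}{2\Lambda}&=\kappa\sum_{j,k}2y_ja_js_{jk}+D(f)-(1+2\kappa)\sum_ja_j\\
&=\kappa\sum_k\int|f|^2P_k\,d\sigma+D(f)-(1+2\kappa)\sum_ja_j\\
&\ge\sum_ja_j\Big[\kappa\Lambda\delta_j^{-2\kappa}+(1+\kappa)\Lambda^{-1}\delta_j^{2+2\kappa}-(1+2\kappa)\Big].
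\end{aligned}$$
Write $\Lambda=\theta(1+1/\kappa)$ with $\theta>1$. Apply the weighted arithmetic–geometric mean inequality to the first two terms in the bracket. The powers of $\delta_j$ cancel, and
$$(1+\kappa)\,\theta\delta_j^{-2\kappa}+\kappa\,\theta^{-1}\delta_j^{2+2\kappa}\ge(1+2\kappa)\,\theta^{1/(1+2\kappa)}>1+2\kappa .$$
Thus $Q'(0)>0$. $\square$

We now prove $\Lambda(Z)\le1+1/\kappa$ by induction on $n$. For $n=1$ we have $\Lambda=1$.

Let $y_*=\min_j y_j$. For $0\le\tau<y_*$, let $\delta_j(\tau)$ be the separation products of $Z-i\tau$. Then $\Lambda(Z-i\tau)$ is the largest eigenvalue of the Hermitian matrix with diagonal entries $\delta_j(\tau)^{2\kappa}$ and off-diagonal entries
$$\delta_j(\tau)^\kappa\delta_k(\tau)^\kappa\,\frac{2i\sqrt{(y_j-\tau)(y_k-\tau)}}{z_j-\bar z_k-2i\tau}.$$

If $y_j=y_*$ and $k\ne j$, then $|z_j-\bar z_k-2iy_*|=|z_j-z_k|\ne0$. So, as $\tau\to y_*$, the $(j,k)$ entry tends to $0$ and $\rho(z_j-i\tau,z_k-i\tau)$ tends to $1$. The matrix therefore extends continuously to $\tau=y_*$. There it is the direct sum of an identity matrix and the matrix of the points, if any, that remain in $\mathbb H$. By induction, its largest eigenvalue at $y_*$ is at most $1+1/\kappa$.

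If $\Lambda(Z)>1+1/\kappa$, the largest eigenvalue would attain its maximum over $[0,y_*]$ at some $\tau_0<y_*$, with a value above $1+1/\kappa$. This contradicts Lemma 7 applied to $Z-i\tau_0$. Inequality (3) follows. $\square$

## 4. Nearly extremal sets

**Proposition 8.** *For $0<\delta<1$ and $\epsilon>0$, there is a finite set $F$ with $\delta(F)>\delta$ and $\mathcal C(\mu_F)>\Phi(\delta)-\epsilon$.*

*Proof.* It suffices to construct finite sets with $\delta(F)\ge\delta-o(1)$ and $\mathcal C(\mu_F)\ge\Phi(\delta)-o(1)$. One then applies this to a slightly larger $\delta$ and uses the continuity of $\Phi$. The construction uses the familiar device of imitating a martingale by rapidly increasing frequencies.

We work in $\mathbb H$. For a function $u$ on $\mathbb R$, let $u(z)$ denote its Poisson extension. Let $\omega(z,E)$ be harmonic measure, and put
$$g(z,w)=-\log\rho(z,w)^2=\log\Big(1+\frac{4\operatorname{Im}z\operatorname{Im}w}{|z-w|^2}\Big).$$

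**Step 1: a periodic building block.** Choose $\kappa>0$ with $\kappa(1+\kappa)L=1$. For small $y>0$, put
$$\eta=4\pi y,\qquad m=1-\eta/L,\qquad S=\{x:\operatorname{dist}(x,\mathbb Z)\le m/2\}.$$
Define a 1-periodic function $v$ by
$$v(x)=\log\frac{x^2+(1+2\kappa)^2y^2}{x^2+y^2}\quad\Big(|x|\le\frac m2\Big),\qquad v(x)=-\lambda\quad\Big(\frac m2<|x|\le\frac12\Big),$$
where $\lambda$ is chosen so that $v$ has mean zero. Set
$$A=v(iy),\qquad \gamma=\int_{-m/2}^{m/2}e^{v}dx.$$

The function $v_0(s)=\log\frac{s^2+(1+2\kappa)^2}{s^2+1}$ satisfies
$$\int_{\mathbb R}v_0\,ds=4\pi\kappa,\qquad\int_{\mathbb R}(e^{v_0}-1)\,ds=4\pi\kappa(1+\kappa)=\frac{4\pi}L,\qquad v_0(i)=2\log(1+\kappa).$$
Substituting $x=ys$, we find that as $y\to0$,
$$\lambda\to\kappa L,\qquad 0<1-\gamma=y\int_{|s|>m/(2y)}(e^{v_0}-1)\,ds=O(y^2),\qquad e^A\to(1+\kappa)^2.\tag{10}$$
The last limit holds because $v(ys)\to v_0(s)$ pointwise and boundedly.

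**Step 2: adding one generation.** Fix $y$. Consider a triple $(E,u,F)$ in which $E$ is a finite union of compact intervals, $F\subset\mathbb H$ is finite, and $u$ is a piecewise continuous function equal to $-2\log|x|$ for large $|x|$. Associate with it
$$I=\int_Ee^udx,\qquad J=\int_{\mathbb R\setminus E}e^udx,\qquad T=4\pi\sum_{z\in F}(\operatorname{Im}z)\,e^{u(z)},$$
$$W(z)=\sum_{w\in F\setminus\{z\}}g(z,w)+L\,\omega(z,E)\qquad(z\in F).$$
For a large integer $N$, define a new triple by
$$E'=\{x\in E:Nx\in S\},\qquad u'(x)=u(x)+1_E(x)v(Nx),\qquad F'=F\cup X,$$
where $X=\{(j+iy)/N:j\in\mathbb Z,\ j/N\in E\}$. Primes will denote the quantities attached to the new triple. We claim that, as $N\to\infty$,
$$I'\to\gamma I,\qquad J'\to J+(1-m)e^{-\lambda}I,\qquad\liminf T'\ge T+\eta e^AI,\tag{11}$$
$$W'(z)\to W(z)\quad(z\in F),\qquad\limsup\,\max_{z\in X}W'(z)\le L+\eta^2/12.\tag{12}$$

Recall that $\int\varphi(x)\psi(Nx)\,dx\to\int\varphi\cdot\int_0^1\psi$ whenever $\varphi\in L^1$ and $\psi$ is bounded and 1-periodic. This gives the limits of $I'$ and $J'$. It also gives, for fixed $z\in\mathbb H$,
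$$u'(z)\to u(z),\qquad\omega(z,E')\to m\,\omega(z,E).$$
In particular, the contribution of $F$ to $T'$ tends to $T$.

At $w=x+iy/N\in X$, the Poisson extension of $v(N\cdot)$ equals $A$. Hence
$$|u'(w)-u(w)-A|\le\|v\|_\infty\,\omega(w,\mathbb R\setminus E).$$
It follows that $u'(w)=u(x)+A+o(1)$, uniformly for $x$ in any compact subset of the interior of $E$ that avoids the jumps of $u$. Since $4\pi\operatorname{Im}w=\eta/N$, Riemann sums show that the contribution of $X$ to $T'$ has lower limit at least $\eta e^AI$. This proves (11).

For $z\in F$, another Riemann sum gives
$$\sum_{w\in X}g(z,w)\to4y\int_E\frac{\operatorname{Im}z}{|z-x|^2}\,dx=\eta\,\omega(z,E).$$
As $\eta+Lm=L$, we get $W'(z)\to W(z)$.

For $z\in X$, the sum $\sum_{w\in F}g(z,w)$ tends to $0$ uniformly. Also $\omega\le1$, and
$$\sum_{w\in X\setminus\{z\}}g(z,w)\le\sum_{j\ne0}\frac{4y^2}{j^2}=\frac{\eta^2}{12}.$$
This proves (12).

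**Step 3: iteration.** Start with $E=[0,1]$, $u=-2\log^+|x|$ and $F=\emptyset$. Then $(I,J,T)=(1,3,0)$. Given $n$ and $\epsilon'>0$, apply Step 2 $n$ times, each time with $N$ sufficiently large.

By (12), we can keep $W<L+\eta^2$ on $F$ at every stage. So the final set satisfies
$$\delta(F)\ge\delta e^{-\eta^2/2}.$$
By (11), with $\Gamma_n=1+\gamma+\dots+\gamma^{n-1}$, we can also arrange that
$$T\ge\eta e^A\Gamma_n-\epsilon',\qquad I+J\le\gamma^n+3+(\eta/L)e^{-\lambda}\Gamma_n+\epsilon'.$$

Testing with the outer function $f\in H^2$ for which $|f|^2=e^u$ gives $\mathcal C(\mu_F)\ge T/(I+J)$. For large $n$ and small $\epsilon'$, the resulting lower bound is arbitrarily close to
$$\frac{\eta e^A}{3(1-\gamma)+(\eta/L)e^{-\lambda}} .$$
By (10), as $y\to0$ this tends to
$$L(1+\kappa)^2e^{\kappa L}=(1+1/\kappa)\,\delta^{-2\kappa}=\Phi(\delta).\qquad\square$$

## 5. Proofs of Theorem 1, Corollary 2 and the sharpness of (3)

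**Upper bounds.** If $\delta(Z)\ge\delta$, then (3) gives
$$C_0\le\delta^{-2\kappa}C_{2\kappa}\le(1+1/\kappa)\,\delta^{-2\kappa}.\tag{13}$$
By (4), $C_0\le\Phi(\delta)$. Since $C_{-q}\le\delta^{-q}C_0$, Lemma 5 gives the rest of (2).

If $R f=(\langle f,h_{z_j}\rangle)_j$, then $G_Z=RR^*$. Hence $\|G_Z\|=C_0$ and $\|G_Z^{-1}\|=M_2(Z)^2$. The remaining bounds follow from the identities
$$\Phi(\delta)/\delta=e^{t+\sinh t},\qquad\delta^2/\Phi(\delta)=\exp(1-t-e^t).$$

**Sharpness of (3).** Given $\kappa$, choose $\delta$ with $\kappa(1+\kappa)L=1$. For the sets of Proposition 8, the first inequality in (13) shows that $C_{2\kappa}$ comes arbitrarily close to $\delta^{2\kappa}\Phi(\delta)=1+1/\kappa$. This completes the proof of Theorem 3.

**A lower bound for $M_p$.** If $\delta(Z)>0$, then for all $p$ and $\kappa$,
$$M_p(Z)\ge C_0^{\alpha}\Big(\frac{C_0}{1+1/\kappa}\Big)^{1/(2\kappa)}.\tag{14}$$
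For $p\le1$, this follows from Lemma 5 and (13) with $\delta=\delta(Z)$. For $p>1$, Hölder's inequality gives $C_0\le C_{-q}^{\theta}C_{2\kappa}^{1-\theta}$ with $\theta=2\kappa/(2\kappa+q)$. Thus
$$C_{-q}\ge C_0\,(C_0/C_{2\kappa})^{q/(2\kappa)},$$
and (14) follows from (3) and Lemma 5.

**Gluing.** Let $F_1,F_2,\dots$ be finite subsets of $\mathbb D$ with $\delta(F_k)>d_k>0$. We place Möbius copies of them one after another. As a new copy is moved towards the circle, its $\rho$-distances to the points already placed tend to $1$.

We can therefore preserve, at each finite stage, the strict inequalities $\delta_j>d_k$ for all points $z_j$ of the $k$th copy and all $k$ used so far. The union $Z$, listed block by block, satisfies $\delta_j\ge d_k$ on its $k$th block.

**Equality in Theorem 1.** By Proposition 8, we may glue with $d_k=\delta$ and $\mathcal C(\mu_{F_k})\to\Phi(\delta)$. Every tail $Z_N$ has $\delta(Z_N)\ge\delta$ and contains all but finitely many blocks. Hence $C_0(Z_N)=\Phi(\delta)$.

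Now (14), with the minimizing $\kappa$ from (4), gives $M_p(Z_N)\ge\Phi(\delta)^\alpha/\delta$ for all $p$. So equality holds in (2). The case $p=1$ shows that $\delta(Z_N)=\delta$, and the case $p=2$ shows that the lower bound for the Gram matrix is sharp. $\square$

**Proof of Corollary 2.** Clearly $\delta(Z_N)\ge\inf_{j\ge N}\delta_j$. Conversely, for $j\ge N$,
$$\delta_j\ge\delta(Z_N)\prod_{k<N}\rho(z_j,z_k),$$
and the finite product tends to $1$ as $j\to\infty$. So $\delta(Z_N)\le d$, and therefore $\delta(Z_N)\uparrow d$.

For any sequence $Z$, testing with $h_{z_j}$ gives
$$\mathcal C(\mu_Z)\ge1+\sum_{k\ne j}\big(1-\rho(z_j,z_k)^2\big)\ge2-\delta_j^2 .$$
Part (a) follows by applying this estimate, Lemma 5 and Theorem 1 to the tails.

The inequalities in (b) follow from Theorem 1 and (5). For equality, glue with $d_k\uparrow1$ and $\mathcal C(\mu_{F_k})\ge\Phi(d_k)-(1-d_k^2)$. The resulting sequence is thin. If $N$ is the first index of the $k$th block, then
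$$\varepsilon_N\le\sqrt{1-d_k^2},\qquad\mathcal C(\mu_{Z_N})\ge1+2\sqrt{1-d_k^2}-O(1-d_k^2).$$
It remains to note that $\|G_Z-I\|\ge C_0-1$ and, by Lemma 5, $M_p\ge C_0^\alpha$. $\square$

## 6. Proof of Theorem 4

**The inequality.** We use Jones's exponential damping [7], as in [9]. The new point is to order the points by the size of $|f|$ rather than by height.

Work in $\mathbb H$, and first let $\mu=\sum_{j=1}^n\beta_j[z_j]$ with $\beta_j>0$ and $\mathcal R(\mu)=1$. Given $f\in H^2$, put $f_j=|f(z_j)|^2$, and number the points so that $f_1\ge\dots\ge f_n$. Define
$$U_j=\sum_{k<j}\beta_kP_k+\tfrac12\beta_jP_j,\qquad V_j=\int U_jP_j\,d\sigma=\sum_{k<j}\beta_ks_{jk}+\tfrac12\beta_js_{jj}.$$

By convexity, $be^{-a-b/2}\le\int_a^{a+b}e^{-s}ds$ for $a,b\ge0$. Summing gives $\sum_j\beta_jP_je^{-U_j}\le1$ on $\mathbb R$. Jensen's inequality and the subharmonicity of $\log|f|$ then yield
$$\|f\|_2^2\ge\sum_j\beta_j\int|f|^2e^{-U_j}P_j\,d\sigma\ge\sum_j\beta_jf_je^{-V_j}.\tag{15}$$
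By the ordering and (6),
$$\sum_j\beta_jf_jV_j=\frac12\sum_{j,k}\beta_j\beta_k\min(f_j,f_k)\,s_{jk}\le\sum_j\beta_jf_j\sum_k\beta_k|h_j(z_k)|^2\le\sum_j\beta_jf_j .$$
So the average of the $V_j$ with weights $\beta_jf_j$ is at most $1$. Applying Jensen's inequality to (15) gives $\|f\|_2^2\ge e^{-1}\int|f|^2d\mu$.

Now let $\mu$ be any measure with $\mathcal R(\mu)<\infty$, and let $E\subset\operatorname{supp}\mu$ be compact. Then $\mu(E)<\infty$. Approximate $\mu|_E$ weakly by finitely supported measures $\mu_n$ on $E$. Since $|h_z(w)|^2$ is uniformly continuous on $E\times E$, we have $\limsup\mathcal R(\mu_n)\le\mathcal R(\mu)$. Hence $\int_E|f|^2d\mu\le e\,\mathcal R(\mu)\|f\|_2^2$. Exhausting the support proves $\mathcal C(\mu)\le e\,\mathcal R(\mu)$.

**Havin's characteristic.** Return to $\mathbb D$. If $c_H(Z)<\infty$, then $\delta(Z)>0$. Put $\nu=\sum_j\delta_j^{-1}(1-|z_j|^2)[z_j]$. Lemma 5 gives
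$$M_\infty(Z)=\mathcal C(\nu)\le e\,\mathcal R(\nu)=e\,c_H(Z).$$
Since $1-\rho^2\le-\log\rho^2$, the extremal sequence of Theorem 1 has $c_H\le(1+L)/\delta$, while $M_\infty=\Phi(\delta)/\delta$. By (5), $\Phi(\delta)/(1+L)\to e$ as $\delta\to0$. So $e$ is best possible here.

**Sharpness when all kernels are tested.** Let $F=\{z_k\}\subset\mathbb D$ be finite with $\delta(F)\ge\delta$, where $L>1$. Put $\ell=\sqrt L$ and $r=e^{-\ell}$. For every $z\in\mathbb D$,
$$\int|h_z|^2d\mu_F=\sum_k\big(1-\rho(z,z_k)^2\big)\le V(z):=2\sum_k\min\Big(\log\frac1{\rho(z,z_k)},\,\ell\Big).$$
The function $V$ is continuous on $\overline{\mathbb D}$, vanishes on the circle, and is harmonic outside the discs $\rho(\cdot,z_k)\le r$. It therefore attains its maximum at a point $z$ with $\rho(z,z_j)\le r$ for some $j$.

For $k\ne j$, let $s=\max(\rho(z,z_k),r)$. The triangle inequality for $\rho$ gives $\rho(z_j,z_k)\le(s+r)/(1+rs)$. Hence
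$$\log\frac1{\rho(z_j,z_k)}\ge\log\frac1s-r\Big(\frac1s-s\Big)\ge\Big(1-\frac1\ell\Big)\log\frac1s .$$
The last step uses $2e^{-\ell}\sinh x\le x/\ell$ for $0\le x\le\ell$, which holds by convexity. Summing over $k\neq j$ gives
$$\sup_{\mathbb D}V\le2\ell+\frac{\ell}{\ell-1}L=L+O(\sqrt L)\qquad(L\to\infty).\tag{16}$$
By Proposition 8 and (5), $F$ can be chosen with $\mathcal C(\mu_F)=(e+o(1))L$. So $e$ cannot be lowered. $\square$

**Remark.** Uchiyama's lemma states that every bounded subharmonic $\varphi\le0$ satisfies
$$\frac1{2\pi}\int_{\mathbb D}|f|^2\log\frac1{|z|}\,\Delta\varphi\le e\,\|\varphi\|_\infty\|f\|_2^2 .$$
It was conjectured in [10] that this $e$ is sharp, and Fladung and Petermichl [3] proved sharpness in a dyadic model. Our examples prove the conjecture itself.

Take $\varphi=-V$. Then $\Delta\varphi/2\pi=2\sum_k\omega_k$, where $\omega_k$ is harmonic measure at $z_k$ for the disc $\rho(\cdot,z_k)<r$. We have $2\log(1/|z|)\ge1-|z|^2$. Moving $z_k$ to the origin and using the sub-mean value inequality gives
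$$\int|f|^2(1-|z|^2)\,d\omega_k\ge(1-r^2)(1-|z_k|^2)|f(z_k)|^2 .$$
So the best constant is at least $(1-r^2)\,\mathcal C(\mu_F)/\sup V$, which is at least $e-o(1)$ by (16).
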